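\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A universal exponent for monomial progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a subset of $\{1,\dots,N\}$ with no configuration $x$, $x+y$, \dots, $x+y^k$ has density $O_k(\exp(-(\log N)^{1/100}))$. The same exponent serves for every progression of monomials of distinct degrees, whatever its length.
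\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Density bound}
Peluse and Prendiville \cite{PP1,PP2} showed that a subset of $\{1,\dots,N\}$ with no configuration $x$, $x+y$, $x+y^2$ has $O(N/(\log N)^c)$ elements, and asked about longer progressions. Building on work of Peluse \cite{Pel}, Shao and Wang \cite{SW} proved a bound of this shape for all polynomials with distinct degrees and zero constant term. For three or more terms this is the best bound we know of in the literature; see the account in \cite{KMTT}.

The exponent $c$ in these theorems is governed by the number of applications of the Cauchy--Schwarz inequality. It is $2^{-150}$ in \cite{PP2}, and it deteriorates as the length or the degrees grow. For monomials we obtain a quasipolynomial bound whose exponent does not deteriorate at all.

\begin{theorem}[Density bound]\label{main}
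Let $d_1<\dots<d_k$ be positive integers and let $c_1,\dots,c_k$ be non-zero integers. If $A\subset\{1,\dots,N\}$ contains no configuration
\begin{equation}\label{config}
x,\ x+c_1y^{d_1},\ \dots,\ x+c_ky^{d_k}\qquad(y\in\N),
\end{equation}
then
\[
|A|\ll N\exp\bigl(-(\log N)^{1/100}\bigr).
\]
Only the implied constant depends on $k$, the $c_i$ and the $d_i$.
\end{theorem}

No such statement holds for arithmetic progressions. These obey a quasipolynomial bound \cite{OA2}, but Rankin's construction \cite{Ran} forces the exponent to tend to zero with the length.

We deduce Theorem \ref{main} from a lower bound on the number of configurations.

\begin{theorem}[Number of configurations]\label{count}
Let $L$ be an integer which is sufficiently large in terms of \eqref{config}. If $N\geq\exp(L^{100})$ and $A\subset\{1,\dots,N\}$ has at least $e^{-L}N$ elements, then $A$ contains \eqref{config} for at least $\exp(-L^{60})N^{1+1/d_k}$ pairs $(x,y)$.
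\end{theorem}

We have not optimised the number $1/100$. When $k=1$ much more is known: Green and Sawhney \cite{GS} reached the exponent $1/2$ for square differences, and a power saving is proved in \cite{OA1}. Our method does not give a power saving for $k\geq2$.

\subsection{A level inequality without logarithms}
The main new ingredient concerns the rational Fourier coefficients of a sparse set. Write $\omega(q)$ for the number of distinct primes dividing $q$.

\begin{theorem}[Level inequality]\label{level}
There is an absolute constant $C$ with the following property. Let $L\geq C$ be an integer and let $N\geq\exp(L^{40})$. Suppose that $f:\{1,\dots,N\}\to[0,e^L]$ has average at most $3/2$ on every congruence class of modulus at most $\exp(L^{14})$. Then for $1\leq j\leq L$ we have
\[
\sum_{\substack{q\leq L^L\\ \omega(q)=j}}\Biggl(\ \sum_{\substack{a \bmod q\\(a,q)=1}}\biggl|\frac1N\sum_{x\leq N}f(x)e(ax/q)\biggr|^2\Biggr)^{5/4}\leq C^j.
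\]
\end{theorem}

The closest earlier result is the arithmetic level-$d$ inequality of Green and Sawhney \cite{GS}, which rests on the global hypercontractivity of \cite{KLLM,KLM}. Under a weaker local hypothesis, it bounds sums of this kind with exponent $1$ in place of $5/4$, and the bound is of the shape $(CL/j)^j$. Raising the exponent removes the dependence on $L$. In this respect Theorem \ref{level} resembles the theorem of Kelley and Meka \cite{KM} that a set with no density increment has an almost flat self-convolution, although the proof is different.

\subsection{Lower-order terms}
The exponent cannot be made universal over all progressions of distinct degrees.

\begin{theorem}[Failure beyond monomials]\label{lower}
Let $s\in\N$ and $k=2^s$. For large $N$ there is a subset of $\{1,\dots,N\}$ of density at least $\exp(-O_s((\log N)^{1/(s+1)}))$ which contains no configuration
\[
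x,\ x+y+y^2,\ x+2y+y^3,\ \dots,\ x+ky+y^{k+1}\qquad(y\neq0).
\]
\end{theorem}

This is an easy consequence of Rankin's construction, and is proved in \S\ref{lower sec}.

\subsection{An outline of our argument}
Let $A$ have density $e^{-L}$. The multilinear Weyl inequality of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}, a descendant of the inverse theorems in \cite{PP1,PP2,Pel}, reduces the count of \eqref{config} to rational frequencies. It saves a factor $p^{-\gamma}$ for each prime $p$ in the denominator, where $\gamma>0$ is tiny and depends on the configuration. If one estimates the Fourier coefficients in $\ell^2$, then each prime costs a power of $L$. All primes up to $L^{O(1/\gamma)}$ then need separate treatment, and $\gamma$ enters the final exponent.

Our level inequality costs only a constant for each prime. A saving of $p^{-\gamma}$ beats this as soon as $p>L$, however small $\gamma$ may be. There is room to raise the exponent above $2$ for the following reason. A prime which divides the denominators of exactly two of the $k+1$ frequencies gains $p^{-1/2}$ from Weil's bound, while a prime which divides three or more can be summed in $\ell^3$.

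To prove the level inequality we argue by duality. We decompose a low-degree polynomial by repeatedly conditioning on its most influential variables, as in the regularity lemma of \cite{DSTW}. The local hypothesis controls the conditioned variables. The others are controlled by hypercontractivity, and the difference between two norms pays for the resulting powers of $L$. The residues of an integer have only limited independence, and we deal with this using Bazzi's theorem \cite{Baz}.

In \S\ref{iteration sec} we reduce Theorem \ref{count} to a counting lemma. We prove the level inequality in \S\ref{level sec}, count configurations modulo large primes in \S\ref{local sec}, and return to the integers in \S\ref{counting sec}. The lifting of rational Fourier coefficients to a product of cyclic groups follows \cite{GS,OA1}.

\subsection{Notation}
We write $\N=\{1,2,\dots\}$, $[X]=\N\cap[1,X]$ and $e(\theta)=e^{2\pi i\theta}$. Norms on $\Z^k$ use counting measure, and norms and averages on finite groups use the uniform probability measure. For $f:\Z\to\mathbb C$ we put $\hat f(\xi)=\sum_xf(x)e(-\xi x)$. Denominators of rationals are always taken in lowest terms.

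The configuration is fixed throughout, and we set
\[
P_0=0,\qquad P_i(y)=c_iy^{d_i},\qquad d=d_k,\qquad\varepsilon=\frac1{10(k+1)}.
\]
Implied constants, and positive constants $C$ and $c$, may depend on the configuration, except in \S\ref{level sec} where they are absolute. The integer $L$ is large in terms of all these constants, and $o(1)$ refers to $L\to\infty$.

\section{The density increment iteration}\label{iteration sec}

Let $N\geq\exp(L^{100})$. Partition $\Z$ into the intervals $m\ell+[\ell]$ with $m\in\Z$, where $\ell=\lceil\exp(L^{60})\rceil$. A \emph{$W$-cell} is the intersection of one of these intervals with a congruence class modulo $W^{L^{37}}$. If $W\leq\exp(L^{16})$, then every $W$-cell is an arithmetic progression of length at least $\exp(L^{59})$.

\begin{definition}[Regular triple]\label{regular}
The triple $(Z,W,\alpha)$ is \emph{regular} for $A$ if the following hold.
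\begin{enumerate}
\item The integer $W\leq\exp(L^{16})$ is squarefree and divisible by every prime $p\leq L$.
\item The set $Z\subset[2N]$ is a union of $W$-cells, and $|Z|\geq\exp(-L^{16})N$.
\item We have $\alpha\geq e^{-L}/4$, and $A$ has density at least $\alpha$ on each cell $R\subset Z$.
\item If $R\subset Z$ is a cell and $q\leq\exp(L^{14})$ is coprime to $W$, then $A$ has density at most $(1+\varepsilon/2)\alpha$ on the intersection of $R$ with any class modulo $q$.
\end{enumerate}
\end{definition}

The proof of the next lemma occupies \S\S\ref{level sec}--\ref{counting sec}.

\begin{lemma}[Counting lemma]\label{counting}
If $A\subset[N]$ has a regular triple, then it contains \eqref{config} for at least $\exp(-L^{60})N^{1+1/d}$ pairs $(x,y)$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{main} and \ref{count} given Lemma \ref{counting}]
Theorem \ref{main} follows from Theorem \ref{count} with $L=\lfloor(\log N)^{1/100}\rfloor$. It therefore suffices to find a regular triple when $|A|\geq e^{-L}N$.

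Let $W_0=\prod_{p\leq L}p$ and $\alpha_0=e^{-L}/4$. Let $Z_0\subset[2N]$ be the union of the $W_0$-cells on which $A$ has density at least $\alpha_0$. This contains at least half of $A$.

Suppose that $Z_n$ is a union of $W_n$-cells, on each of which $A$ has density at least $\alpha_n$. If the cells satisfying (4) make up at least half of $Z_n$, then we keep only those cells and stop. Otherwise there is a single $q$ for which the cells violating (4) make up a proportion at least $\frac12\exp(-L^{14})$ of $Z_n$. Set
\[
W_{n+1}=W_n\prod_{p\mid q}p,\qquad\alpha_{n+1}=(1+\varepsilon/4)\alpha_n.
\]
In each violating cell $R$, the offending class has at least $|R|/2q$ elements and is a union of $W_{n+1}$-cells. Those on which $A$ has density at least $\alpha_{n+1}$ make up a proportion at least $\varepsilon\alpha_n/4$ of this class. Their union $Z_{n+1}$ thus satisfies $|Z_{n+1}|\geq\exp(-3L^{14})|Z_n|$.

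Since $\alpha_n\leq1$, we stop after $O(L)$ steps. Throughout the process both $\log W_n$ and $\log(N/|Z_n|)$ are $O(L^{15})$, so the final triple is regular.
\end{proof}

\section{The level inequality}\label{level sec}

Let $\cP$ be a set of primes not exceeding $L^L$. For $p\in\cP$ let $m_p$ be the largest power of $p$ not exceeding $L^L$. Put $\Omega_p=\Z/m_p\Z$, $\Omega_S=\prod_{p\in S}\Omega_p$ and $\Omega=\Omega_{\cP}$. A \emph{cylinder of width $w$} is a subset of $\Omega$ obtained by fixing at most $w$ coordinates. A probability measure on $\Omega$ is \emph{$r$-uniform} if its marginal on every set of at most $r$ coordinates is uniform.

Let $\E_p$ denote averaging over the coordinate $p$, and let $\Delta_T=\prod_{p\in T}(1-\E_p)$. For a measure $\nu$ on $\Omega$, let $\nu_T$ be the result of applying $\Delta_T$ to the density of the marginal of $\nu$ on $\Omega_T$. This is the part of the Fourier series of $\nu$ coming from the characters which are non-trivial at exactly the primes in $T$.

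\begin{definition}[Tame measure]
A non-negative measure $\nu$ on $\Omega$ is \emph{tame of order $m$} if
\begin{enumerate}
\item every cylinder $B$ of width $mL^{12}$ satisfies $\nu(B)\leq2|B|/|\Omega|$;
\item $\nu\leq e^{2L}\lambda$ for some $mL^{35}$-uniform probability measure $\lambda$.
\end{enumerate}
\end{definition}

For $a\in\Omega_S$, let $\nu^{S,a}$ be $|\Omega_S|$ times the restriction of $\nu$ to $\{x_S=a\}$, viewed as a measure on $\Omega_{\cP\setminus S}$. If $\nu$ is tame of order $m\geq2$ and $|S|\leq L^{12}$, then $\nu^{S,a}$ is tame of order $m-1$. Taking marginals preserves tameness. For disjoint $S$ and $T$ we have
\begin{equation}\label{freeze}
\nu_{S\cup T}(a,\cdot)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}(\nu^{S',a})_T,
\end{equation}
where on the right $a$ is restricted to $S'$.

\begin{lemma}[Integer sets give tame measures]\label{tame}
Let $R$ be an arithmetic progression of length at least $\exp(L^{40})$ whose common difference is coprime to $|\Omega|$. Suppose that $f:R\to[0,4e^L]$ has average at most $3/2$ on every class modulo $q$, whenever $q$ divides $|\Omega|$ and $q\leq\exp(L^{14})$. Then the image in $\Omega$ of the measure $f/|R|$ is tame of order $3$.
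\end{lemma}

\begin{proof}
A cylinder of width $3L^{12}$ is a class of modulus at most $\exp(L^{14})$, which gives the first condition. Let $\lambda_0$ be the image of the uniform probability measure on $R$, let $\rho$ be its density, and let $r=3L^{35}$. The marginals of $\lambda_0$ on at most $r$ coordinates have density $1+O(\exp(L^{37})/|R|)$. Hence the function $\rho'=\sum_{1\leq|T|\leq r}(\lambda_0)_T$ satisfies $|\rho'|\leq1$. Now $(\rho-\rho'+1)/2$ is at least $\rho/2$ and is the density of an $r$-uniform probability measure.
\end{proof}

Bazzi's theorem \cite{Baz,Raz} states that the probability of satisfying a DNF formula with $m$ terms changes by at most $\eta$ when independent unbiased bits are replaced by $C\log^2(m/\eta)$-wise independent unbiased bits. We need it for larger alphabets.

\begin{lemma}[Unions of cylinders]\label{bazzi}
If $\lambda$ is $L^{34}$-uniform and $B\subset\Omega$ is a union of cylinders of width $L^{12}$, then $\bigl|\lambda(B)-|B|/|\Omega|\bigr|\leq\exp(-L^{16})$.
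\end{lemma}

\begin{proof}
Let $b=2L^{16}$ and identify $\Omega_p$ with $\{0,\dots,m_p-1\}$. Given $x$, put $u_p=\lfloor2^b(x_p+\xi_p)/m_p\rfloor$, where the $\xi_p$ are independent and uniform in $[0,1)$. The binary digits of the $u_p$ are unbiased. They are independent if $x$ is uniform, and $L^{34}$-wise independent if $x$ has law $\lambda$. In both cases $x_p=\lfloor m_pu_p/2^b\rfloor$ for all $p$, outside an event of probability at most $L^{2L}2^{-b}$.

Prescribing $\lfloor m_pu_p/2^b\rfloor$ confines $u_p$ to an interval, which is a union of at most $2b$ dyadic intervals. So, outside the exceptional event, membership of $B$ is given by a DNF formula in the digits with at most $(2bL^{2L}+1)^{L^{12}}\leq\exp(L^{14})$ terms. Apply Bazzi's theorem with $\eta=\frac12\exp(-L^{16})$.
\end{proof}

Our application requires a stronger form of Theorem \ref{level}, in which sums over primes alternate with averages over residues.

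\begin{definition}[Arrays]
Let $C_1,\dots,C_j$ be disjoint subsets of $\cP$, and let $X_s=\{(p,a):p\in C_s,\ a\in\Omega_p\}$. An \emph{array} is a function $\phi$ on $X_1\times\dots\times X_j$. Equivalently, it is a family of functions $\phi_T$ on $\Omega_T$, indexed by the transversals $T\in C_1\times\dots\times C_j$. It is \emph{balanced} if $\Delta_T\phi_T=\phi_T$ for all $T$. For a function $g$ on $X_s$ put
\[
\norm{g}_{q,t}=\Bigl(\sum_{p\in C_s}\norm{g(p,\cdot)}_{L^t(\Omega_p)}^q\Bigr)^{1/q}.
\]
Given exponents $(q_s,t_s)_{s\leq j}$, the norm of $\phi$ is obtained by applying $\norm{\cdot}_{q_j,t_j}$ in the last variable, then $\norm{\cdot}_{q_{j-1},t_{j-1}}$ in the one before, and so on. If all the pairs equal $(q,t)$ we write $\norm{\phi}_{q,t}$. When $j=0$ an array is a number and its norm is its modulus.
\end{definition}

These norms decrease with $q_s$ and increase with $t_s$. Averaging over $a$ in one variable is a contraction, so the map $(\phi_T)\mapsto(\Delta_T\phi_T)$ has norm at most $2^j$. We write $\nu_\bullet$ for the array $(\nu_T)$.

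\begin{lemma}[Iterated level inequality]\label{iterated}
If $\nu$ is tame of order $1$ and $j\leq L^2$, then $\norm{\nu_\bullet}_{5/2,2}\ll32^j$.
\end{lemma}

The dual norm is $\norm{\cdot}_*=\norm{\cdot}_{5/3,2}$. We first decompose the polynomial $\sum_T\phi_T$ associated with a dual array. For $J\subset[j]$ write $C_J=\prod_{s\in J}C_s$. Say that a function on $\Omega$ has \emph{depth $w$} if $\Omega$ can be partitioned into cylinders of width $w$ on each of which the function is constant.

\begin{lemma}[Decomposition]\label{decomposition}
For every real balanced array $\phi$ there are real functions $G_I$ such that
\[
\sum_T\phi_T=\sum_{J\subset[j]}\ \sum_{I\in C_J}\Delta_IG_I,\qquad
\sum_{I\in C_J}\norm{G_I}_2^2\leq4^jL^{-2|J|}\norm{\phi}_*^2\quad(J\subset[j]).
\]
For $I\in C_J$, the function $G_I$ has depth $jL^{10}$, and depends only on the coordinates in $I$ and in $\bigcup_{s\notin J}C_s$.
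\end{lemma}

\begin{proof}
We induct on $j$, the case $j=0$ being trivial. Assume that $\norm{\phi}_*=1$. Let $\phi_{p,a}$ be the array on $C_2,\dots,C_j$ obtained by freezing the first variable, and let $w_p=(\E_a\norm{\phi_{p,a}}_*^2)^{1/2}$. Then $\sum_pw_p^{5/3}=1$. The set $H=\{p:w_p>L^{-6}\}$ has at most $L^{10}$ elements, and
\begin{equation}\label{light}
\sum_{p\notin H}w_p^2\leq L^{-2}.
\end{equation}
For $x\in\Omega_H$ put $\psi_x=\sum_{p\in H}\phi_{p,x_p}$. We claim that
\begin{equation}\label{heavy}
\E_x\norm{\psi_x}_*^2\leq4.
\end{equation}
All the exponents defining $\norm{\cdot}_*$ lie in $[5/3,2]$. Hence, for arrays $v_p$ and independent random signs $\epsilon_p$, Minkowski's inequality gives
\[
\Bigl(\E\Bigl\|\sum\epsilon_pv_p\Bigr\|_*^2\Bigr)^{1/2}
\leq\Bigl\|\Bigl(\sum v_p^2\Bigr)^{1/2}\Bigr\|_*
\leq\Bigl\|\Bigl(\sum|v_p|^{5/3}\Bigr)^{3/5}\Bigr\|_*
\leq\Bigl(\sum\norm{v_p}_*^{5/3}\Bigr)^{3/5}.
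\]
The arrays $\phi_{p,x_p}$ are independent and have mean zero. By symmetrisation, the left side of \eqref{heavy} is at most $4\,\E_x(\sum_p\norm{\phi_{p,x_p}}_*^{5/3})^{6/5}$. The claim now follows from the triangle inequality in $L^{6/5}$.

Write $G_I[\psi]$ for the functions which the induction hypothesis attaches to an array $\psi$. If $1\notin J$, put $G_I(x)=G_I[\psi_{x_H}](x)$. If $1\in J$ and $I=(p,I')$, put $G_I(x)=G_{I'}[\phi_{p,x_p}](x)$ when $p\notin H$, and $G_I=0$ otherwise. The terms of the first kind sum to the part of $\sum_T\phi_T$ whose first prime lies in $H$. Those of the second kind sum to the rest, since the part with first prime $p$ is fixed by $1-\E_p$. The bounds follow from \eqref{heavy} and \eqref{light} respectively.
\end{proof}

\begin{proof}[Proof of Lemma \ref{iterated}]
We have $\sum_T\E(\nu_T\phi_T)=\int\sum_T\Delta_T\phi_T\,d\nu$. By duality, it suffices to show that $|\int\sum_T\phi_T\,d\nu|\ll16^j$ for each real balanced array with $\norm{\phi}_*=1$. Apply Lemma \ref{decomposition}, fix $J$, and put $n=|J|$ and $G=\sum_{I\in C_J}\Delta_IG_I$. We must show that
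\begin{equation}\label{goal}
\int|G|\,d\nu\ll8^j.
\end{equation}
Every $G_I$ has depth $L^{12}$, and a non-negative function of this depth has $\nu$-integral at most twice its mean. This settles the case $n=0$, so suppose that $n\geq1$.

Let $x'$ be a uniformly random element of $\Omega$. For $J'\subset J$, let $x^{J'}$ agree with $x'$ on $\bigcup_{s\in J'}C_s$ and with $x$ elsewhere. Define
\[
D_I=\sum_{J'\subset J}(-1)^{|J'|}G_I(x^{J'}),\qquad\tilde G=\sum_{I\in C_J}D_I,\qquad\cV=2^n\sum_{I\in C_J}\sum_{J'\subset J}G_I(x^{J'})^2.
\]
Then $G=\E_{x'}\tilde G$ and $\sum_ID_I^2\leq\cV$. Write $\tilde\nu$ for the product of $\nu$ with the law of $x'$. The first tameness condition gives
\begin{equation}\label{variance}
\int\cV\,d\tilde\nu\leq K_0:=2\cdot4^{n+j}L^{-2n}.
\end{equation}

Fix $K\geq K_0$, and suppose for the moment that $x$ is uniform. Exchanging $x_p$ and $x'_p$, for a prime $p\in\bigcup_{s\in J}C_s$, preserves $\cV$ and changes the sign of exactly those $D_I$ with $p\in I$. Perform these exchanges at random. Bonami's inequality for polynomials of degree $n$ in random signs \cite[Chapter 9]{OD} gives
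\begin{equation}\label{bonami}
\E\bigl(\tilde G^{2L}e^{-\cV/K}\bigr)\leq(2L)^{nL}\,\E\bigl(\cV^Le^{-\cV/K}\bigr)\leq(2L)^{nL}(LK)^L.
\end{equation}

We next compare with the $L^{35}$-uniform measure $\lambda$ in the definition of tameness. Fix $x'$. We can write $\cV=\sum_Bv_B1_B$, with $v_B\geq0$ and cylinders $B$ of width $L^{12}$. Select each $B$ independently with probability $1-e^{-v_B/K}$. Then $e^{-\cV(x)/K}$ is the probability that $x$ lies outside the union of the selected cylinders.

A cylinder of width $L^{12}$ has uniform measure at least $\exp(-L^{14})$, and $\norm{G_I}_2\leq2^j$. So $\tilde G$ is a combination of indicators of such cylinders, with coefficients of total modulus at most $\exp(3L^{14})$. Hence $\tilde G^{2L}$ is a combination of indicators of cylinders of width $2L^{13}$, with coefficients of total modulus at most $\exp(6L^{15})$. Each of these cylinders has its uniform measure under $\lambda$, and conditioning $\lambda$ on it leaves an $L^{34}$-uniform measure on the other coordinates. By Lemma \ref{bazzi}, giving $x$ the law $\lambda$ changes the left side of \eqref{bonami} by at most $\exp(6L^{15}-L^{16})$. The right side of \eqref{bonami} exceeds $\exp(-L^4)$, so the bound is at most doubled. Since $\nu\leq e^{2L}\lambda$, we obtain
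\[
\bigl\|\tilde G1_{\cV\leq K}\bigr\|_{L^{2L}(\tilde\nu)}\ll(2L)^{(n+1)/2}K^{1/2}\leq(2L)^nK^{1/2}.
\]

The measure $\tilde\nu$ has mass at most $2$, and $\tilde\nu(\cV>2^{i-1}K_0)\leq2^{1-i}$ by \eqref{variance}. Splitting dyadically according to the size of $\cV$ and using H\"older's inequality,
\[
\int|\tilde G|\,d\tilde\nu\ll(2L)^n\sum_{i\geq0}(2^iK_0)^{1/2}2^{-3i/4}\ll(2L)^nK_0^{1/2}\ll8^j.
\]
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
Let $\cP$ consist of all primes up to $L^L$, and let $\nu$ be the measure supplied by Lemma \ref{tame}. The sum in question is at most $\sum_{|T|=j}\norm{\nu_T}_2^{5/2}$. Colour $\cP$ uniformly at random with $j$ colours. A given $T$ of size $j$ is a transversal of the colour classes with probability $j!/j^j\geq e^{-j}$. By Minkowski's inequality, the sum over transversals is at most $\norm{\nu_\bullet}_{5/2,2}^{5/2}$. Now apply Lemma \ref{iterated}.
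\end{proof}

We also need a version in which the exponents vary.

\begin{corollary}[Varying exponents]\label{varying}
Let $\nu$ be tame of order $2$, let $j\leq L^2$, and let $r_1\geq\dots\geq r_j\geq3$. Then the norm of $\nu_\bullet$ with exponents $(5r_s/6,\,2r_s/3)$ is $O(64^j)$.
\end{corollary}

\begin{proof}
Let $\phi=\nu_\bullet/(C64^j)$. For $0\leq s\leq j$, freeze the first $s$ variables of $\phi$. Let $g_s$ be the norm in the remaining variables with exponents $(5/2,2)$, and $h_s$ the norm with the stated exponents. By \eqref{freeze} and Lemma \ref{iterated}, we have $g_s\leq1$ everywhere if $C$ is large enough.

We show by downward induction that $h_s\leq g_s^{3/r_s}$, where $r_0=r_1$. This holds for $s=j$, since $h_j=g_j\leq1$. If it holds for $s\geq1$, then
\[
h_{s-1}\leq\bigl\|g_s^{3/r_s}\bigr\|_{5r_s/6,\,2r_s/3}=g_{s-1}^{3/r_s}\leq g_{s-1}^{3/r_{s-1}}.
\]
In particular $h_0\leq1$.
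\end{proof}

\section{Counting modulo large primes}\label{local sec}

For $1\leq Q\leq Y$, let $\mathfrak M_i(Q,Y)$ be the set of points of $\R/\Z$ within $QY^{-d_i}$ of a rational with denominator at most $Q$. We quote the following special case of the multilinear Weyl inequality.

\begin{theorem}[Kosz--Mirek--Peluse--Wan--Wright \cite{KMPWW}]\label{weyl}
Let $1<p_1,\dots,p_k<\infty$ with $\sum_l1/p_l=1/p\leq1$. There is $\gamma>0$ with the following property. Suppose that $1\leq Q\leq Y$, that $F_l\in\ell^{p_l}(\Z^k)$ for $l\in[k]$, and that some $F_i$ lies in $\ell^2$ and has Fourier transform in the $i$-th variable vanishing on $\mathfrak M_i(Q,Y)$. Then
\[
\Bigl\|\E_{y\in[Y]}\prod_{l=1}^kF_l(\cdot+y^{d_l}e_l)\Bigr\|_p\ll Q^{-\gamma}\prod_{l=1}^k\norm{F_l}_{p_l},
\]
where $e_1,\dots,e_k$ is the standard basis.
\end{theorem}

We fix $\gamma\in(0,1]$ which is valid whenever $p_i=2$ and the other $p_l$ equal $2k$. For periodic functions on $\Z$, define
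\[
\cL(F_0,\dots,F_k)=\E_{x,y}\prod_{i=0}^kF_i(x+P_i(y)),
\]
with $x$ and $y$ ranging over a common period.

\begin{lemma}[One-dimensional Weyl inequality]\label{weyl1}
Let $1\leq i\leq k$.
\begin{enumerate}
\item Let $v_1,\dots,v_k$ be non-zero integers, let $1\leq Q\leq Y$, and let $f_0,\dots,f_k\in\ell^2(\Z)$. If $\hat f_i(\xi)=0$ whenever $v_i\xi\in\mathfrak M_i(Q,Y)$, then, uniformly in the $v_l$,
\[
\Bigl|\sum_x\E_{y\in[Y]}f_0(x)\prod_{l=1}^kf_l(x+v_ly^{d_l})\Bigr|\ll Q^{-\gamma}\norm{f_i}_2\prod_{l\neq i}\norm{f_l}_{2k}.
\]
\item If $F_0,\dots,F_k$ are periodic, and every frequency of $F_i$ has denominator greater than $Q\geq1$, then $|\cL(F_0,\dots,F_k)|\ll Q^{-\gamma}\prod_{l=0}^k\norm{F_l}_{2k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By H\"older's inequality we may assume that $Q$ is large. Let $w\geq0$ be a non-zero Schwartz function on $\R^k$ with compactly supported Fourier transform. For $x\in\Z$ put $F_{l,x}(n)=f_l(x+v\cdot n)w(n/X)$. If $X$ is large, Theorem \ref{weyl} applies to $F_{1,x},\dots,F_{k,x}$ with $Q/2$ in place of $Q$. Pair the resulting average with $F_{0,x}$, sum over $x$, and use H\"older's inequality. Dividing by $X^k$ and letting $X\to\infty$ gives (1).

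For (2), take $v_l=c_l$ and $f_l(x)=F_l(x)w(x/X)$, with a similar cutoff on $\R$. If $Y$ is a large multiple of the period and $X$ is larger still, then (1) applies with $Q/|c_i|$ in place of $Q$. Divide by $X$ and let $X\to\infty$.
\end{proof}

For the rest of this section every prime in $\cP$ exceeds $L$. Call $y\in\Omega_p$ \emph{singular} if $P_i'(y)\equiv P_l'(y)\pmod p$ for some $0\leq i<l\leq k$. The proportion $\delta_p$ of singular residues satisfies
\begin{equation}\label{singular}
\delta_p\ll1/p\leq1/L,\qquad\sum_{p\in\cP}\delta_p\ll\log L.
\end{equation}
Let $\E^\circ$ denote the average over $x\in\Omega_p$ and non-singular $y\in\Omega_p$. Let $\cL^\circ$ be the analogue of $\cL$ on $\Omega$ in which every coordinate of $y$ is non-singular.

By Hensel's lemma, for $i\neq l$ the polynomial $P_l-P_i$ maps each non-singular class modulo $p$ in $\Omega_p$ bijectively onto a class modulo $p$. This has two consequences.

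First, under $\E^\circ$ the pair $(x+P_i(y),x+P_l(y))$ has density $O(1)$ on $\Omega_p^2$. Let $I\subset\{0,\dots,k\}$ have size $r\geq2$, and let $g_i\geq0$ be functions on $X_s$. Order $I$ cyclically, with $i^+$ following $i$, and write $\prod g_i=\prod(g_ig_{i^+})^{1/2}$. H\"older's inequality, first for $\E^\circ$ and then for the sum over $p$, gives
\begin{equation}\label{holder step}
\sum_{p\in C_s}\E^\circ\prod_{i\in I}g_i(p,x+P_i(y))\ll\prod_{i\in I}\norm{g_i}_{r,r/2}.
\end{equation}

Second, the operator taking $g$ to the function $z\mapsto\E^\circ g(z+P_l(y)-P_i(y))$ has norm $O(p^{-1/2})$ on the mean-zero functions in $L^2(\Omega_p)$. Indeed, it annihilates characters of order at least $p^2$, and Weil's bound applies to those of order $p$.

\begin{lemma}[Non-singular terms]\label{nonsingular}
Let $\nu_0,\dots,\nu_k$ be tame of order $2$. For $1\leq j\leq L^2$ and any integers $j_0,\dots,j_k\geq0$, we have
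\[
\Biggl|\sum_{\substack{|T_0|=j_0,\dots,|T_k|=j_k\\|T_0\cup\dots\cup T_k|=j}}\cL^\circ\bigl((\nu_0)_{T_0},\dots,(\nu_k)_{T_k}\bigr)\Biggr|\leq L^{-cj}.
\]
\end{lemma}

\begin{proof}
A term vanishes if some prime lies in exactly one $T_i$. Colour $\cP$ at random with classes $C_1,\dots,C_j$, and retain the terms for which $\bigcup T_i$ is a transversal $(p_1,\dots,p_j)$. On average this multiplies the sum by $j!/j^j\geq e^{-j}$. There are at most $C^j$ choices for the sets $I_s=\{i:p_s\in T_i\}$. Fix the colouring and the $I_s$, and relabel so that the sizes $r_s=|I_s|\geq2$ are non-increasing.

For complex arrays $\phi_i$ on the classes $(C_s)_{s:\,i\in I_s}$, define
\[
B(\phi_0,\dots,\phi_k)=\sum_{p_1\in C_1,\dots,p_j\in C_j}\cL^\circ\bigl(\Delta_{T_0}\phi_{0,T_0},\dots,\Delta_{T_k}\phi_{k,T_k}\bigr),
\]
where $T_i=(p_s)_{s:\,i\in I_s}$. It suffices to bound $B$ by $L^{-cj}$ when $\phi_i=(\nu_i)_\bullet$. We shall prove $|B|\leq K\prod_i\norm{\phi_i}$ for the following three choices of $K$ and of the exponents attached to $C_s$.
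\[
\begin{array}{c|c|c|c}
&r_s\geq3&r_s=2&K\\ \hline
\text{(a)}&(r_s,\,r_s/2)&(2,1)&C^j\\
\text{(b)}&(r_s,\,r_s/2)&(3,2)&C^j\\
\text{(c)}&(1,\infty)&(1,\infty)&L^{-\gamma j/3k}
\end{array}
\]
At the cost of a factor $C^j$, we may assume in each case that the arrays are balanced.

For (a), take absolute values and apply \eqref{holder step} for $s=j,j-1,\dots,1$ in turn.

For (b), first fix $p_s$, $x_{p_s}$ and $y_{p_s}$ for all $s$ with $r_s\geq3$, and fix the other primes too. At each of the other primes, average over $y_{p_s}$ by applying the operator described above to one of the two functions involved. Each remaining variable now occurs in exactly two functions. By the generalised H\"older inequality \cite{Fin}, the average is at most
\[
C^j\prod_{s:\,r_s=2}p_s^{-1/2}\prod_i\norm{\phi_{i,T_i}}_2,
\]
with the norms taken in the unfrozen residues. Each $p_s$ with $r_s=2$ occurs in exactly three factors here. Sum over these primes using the same inequality with exponent $3$, noting that $\sum_{p>L}p^{-3/2}\leq1$. This leaves the $\ell^3L^2$ norm of each $\phi_i$ in its unfrozen variables. By Minkowski's inequality, this is at most the iterated norm with exponents $(3,2)$. Finish by applying \eqref{holder step} to the classes with $r_s\geq3$.

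For (c), normalise so that $\norm{\phi_i}_{1,\infty}\leq1$. Then
\begin{equation}\label{pointwise}
\sum_T|\phi_{i,T}(z)|\leq1\qquad(z\in\Omega).
\end{equation}
The uniform measure on non-singular residues is $(1-\delta_p)^{-1}$ times the difference between the uniform measure on $\Omega_p$ and its restriction to the singular residues. We absorb the factors $(1-\delta_p)^{-1}\leq2$ into the arrays and renormalise, at a cost of $2^j$. Then $B=\sum_{J\subset[j]}\pm B_J$, where $B_J$ uses the restricted measure for $s\in J$ and the full measure otherwise. By \eqref{singular} and \eqref{pointwise} we have $|B_J|\leq(C/L)^{|J|}$, which suffices if $|J|\geq j/2$.

If $|J|<j/2$, fix $p_s$, $x_{p_s}$ and $y_{p_s}$ for $s\in J$. By \eqref{singular}, the total weight of these choices is at most $(C\log L)^j$. For $s\notin J$ and $p\in C_s$, choose unimodular numbers $(\zeta_{p,i})_{i\in I_s}$ uniformly subject to $\prod_i\zeta_{p,i}=1$, independently for different $p$. Put
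\[
F_i=\sum_T\phi_{i,T}\prod_{p\in T}\zeta_{p,i},
\]
where $T$ now runs over the unfrozen primes only. The average of $\prod_{i\in I'}\zeta_{p,i}$ vanishes unless $I'$ is empty or equal to $I_s$. So the sum which remains is $\E_\zeta\cL(F_0,\dots,F_k)$. The $F_i$ are bounded by $1$, by \eqref{pointwise}. Some $i\geq1$ lies in at least $j/2k$ of the sets $I_s$ with $s\notin J$, and every frequency of this $F_i$ has denominator greater than $L^{j/2k}$. Lemma \ref{weyl1}(2) gives $|B_J|\ll(C\log L)^jL^{-\gamma j/2k}$, and (c) follows.

We now use the multilinear Riesz--Thorin theorem for mixed norms \cite{BP}. (To obtain a genuine product of measure spaces, pull back from $X_s$ to $C_s\times\Omega$, and extend $B$ by conditional expectation.) Interpolate between (a), (b) and (c) with weights $\vartheta$, $1-2\vartheta$ and $\vartheta$, where $\vartheta=1/20k$. The resulting constant is at most $C^jL^{-\vartheta\gamma j/3k}$. When $r_s=r\geq3$, the resulting exponents satisfy
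\[
\frac1q=\frac{1-\vartheta}r+\vartheta\leq\frac6{5r},\qquad\frac1t=\frac{2(1-\vartheta)}r\geq\frac3{2r}.
\]
When $r_s=2$, they satisfy $1/q=1/3+5\vartheta/6\leq2/5$ and $t=2$. Corollary \ref{varying}, applied to the numbers $\max(r_s,3)$, bounds the corresponding norm of each $(\nu_i)_\bullet$ by $O(64^j)$. As $L$ is large, the lemma follows.
\end{proof}

The singular residues are rare enough to be handled by conditioning.

\begin{lemma}[Local count]\label{local count}
Let $\nu_0,\dots,\nu_k$ be tame of order $3$. Suppose that each has mass at least $1$, and that its marginal on any set of at most $L$ coordinates has density at most $1+\varepsilon$. Put
\[
F_0=\sum_{|T|\leq kL}(\nu_0)_T,\qquad F_i=\sum_{|T|\leq L}(\nu_i)_T\quad(1\leq i\leq k).
\]
Then $\cL(F_0,\dots,F_k)\geq2^{-k-2}$.
\end{lemma}

\begin{proof}
Let $S$ be the set of $p$ for which $y_p$ is singular. Condition on $S$, $x_S$ and $y_S$, and put $a_i=x_S+P_i(y_S)$. What remains is the form $\cL^\circ$ on $\Omega_{\cP\setminus S}$, applied to the functions $F_i(a_i,\cdot)$.

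Consider the part of $F_i(a_i,\cdot)$ of level $n$, meaning the part whose characters are non-trivial at exactly $n$ primes. By \eqref{freeze}, it is a combination of the level-$n$ parts of marginals of the measures $\nu_i^{S',a_i}$, where $S'\subset S$ and $|S'|\leq kL$. The coefficients have total modulus at most $3^{|S|}$, and the measures are tame of order $2$. If $n+|S|\leq L$, then it is simply the level-$n$ part of $\nu_i^{S,a_i}$.

Expand $\cL^\circ$ according to the total number $j\leq2kL$ of primes involved. By Lemma \ref{nonsingular}, the contribution of a given $j\geq0$ is
\[
\ll(j+1)^{k+1}L^{-cj}3^{(k+1)|S|},
\]
and the last factor may be omitted if $j+|S|\leq L$. The terms with $j+|S|>L$ therefore contribute, on average over $S$,
\[
\ll2^{-L}\,\E(2\cdot3^{k+1})^{|S|}\sum_j2^j(j+1)^{k+1}L^{-cj}\ll2^{-L}L^{O(1)},
\]
by \eqref{singular}. The terms with $j\geq1$ and $j+|S|\leq L$ contribute $O(L^{-c})$.

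Finally suppose that $j=0$ and $|S|\leq L$; the latter holds with probability $1-o(1)$. The term is $\prod_i\rho_i(a_i)\geq0$, where $\rho_i$ is the density of the marginal of $\nu_i$ on $\Omega_S$. Given $S$, the point $a_i$ is uniform. Since $\rho_i\leq1+\varepsilon$ and $\E\rho_i\geq1$, we have $\rho_i(a_i)<1/2$ with probability at most $2\varepsilon$. So these terms contribute at least $(4/5-o(1))2^{-k-1}$.
\end{proof}

\section{The counting lemma}\label{counting sec}

Fix a regular triple $(Z,W,\alpha)$ and put
\[
f=\alpha^{-1}1_{A\cap Z}\leq4e^L,\qquad M=\lceil\exp(L^{40})\rceil.
\]
For $L\leq D\leq2kL^{18}$, let $\Theta_D\subset\mathbb Q/\Z$ consist of the fractions whose denominator is coprime to $W$ and is a product of at most $D$ powers of distinct primes, each power being at most $L^D$. All of these denominators, and $|\Theta_D|$ itself, are at most $\exp(L^{37})$. Every prime not dividing $W$ exceeds $L$, so
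\begin{equation}\label{contains}
\Theta_D\text{ contains every fraction with denominator }q\leq L^D\text{ coprime to }W.
\end{equation}
For a cell $R$ define
\[
F_R^D(z)=\sum_{\theta\in\Theta_D}e(\theta z)\,\E_{x\in R}f(x)e(-\theta x).
\]
For cells $R_0,\dots,R_k$ and $D\leq L^{18}$, define
\[
\cL_D(R_0,\dots,R_k)=\E_{x\in R_0}f(x)\,\E_y\prod_{i=1}^kF_{R_i}^D(x+P_i(y)),
\]
with $y$ ranging over a period. Expanding in characters shows that
\begin{equation}\label{as local}
\cL_D(R_0,\dots,R_k)=\cL(F_{R_0}^{D'},F_{R_1}^D,\dots,F_{R_k}^D)\qquad(D'\geq kD).
\end{equation}

\subsection{Counting on cells}
The following moment bound is a weak form of global hypercontractivity \cite{KLLM}. A similar bound is used in \cite{OA1}.

\begin{lemma}[Moments]\label{moments}
For $L\leq D\leq2kL^{18}$ we have $\norm{F_R^D}_{2k}\leq C^D$.
\end{lemma}

\begin{proof}
Use the notation of \S\ref{level sec} with $L^D$ in place of $L^L$, omitting the primes which divide $W$. Then $F_R^D=\sum_{|T|\leq D}\nu_T$, where $\nu$ is the image of $f1_R/|R|$. If $|S|\leq D$, then $\nu^{S,a}$ comes from a subprogression of $R$ of length at least $M$. The elements of $\Theta_D$ with denominator coprime to its common difference are $M^{-1}$-separated, and multiplication by that difference permutes them. The large sieve gives $\sum_{|T|\leq D}\|(\nu^{S,a})_T\|_2^2\ll e^{2L}$. Hence, by \eqref{freeze},
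\begin{equation}\label{bessel}
\sum_{T\supset S,\ |T|\leq D}\norm{\nu_T(a,\cdot)}_2^2\leq C^D\qquad(a\in\Omega_S).
\end{equation}

By random colouring, it suffices to bound the sum of $\nu_T$ over the transversals of $j\leq D$ disjoint classes. Symmetrise in each class in turn and apply Bonami's inequality. The $L^{2k}$ norm of this sum is then at most $C^j\|(\sum_T\nu_T^2)^{1/2}\|_{2k}$. Expand
\[
\E\Bigl(\sum_T\nu_T^2\Bigr)^k=\sum_{T_1,\dots,T_k}\E\bigl(\nu_{T_1}^2\dotsm\nu_{T_k}^2\bigr).
\]
Fix $T_1,\dots,T_{k-1}$ and the coordinates in their union. There are at most $2^{kD}$ possible intersections of $T_k$ with this union, and \eqref{bessel} applies to each. Removing the factors one at a time in this way gives the bound $C^D$.
\end{proof}

\begin{lemma}[Count on cells]\label{cells}
If $R_0,\dots,R_k$ are cells contained in $Z$ and $D=L^{18}$, then $\cL_D(R_0,\dots,R_k)\geq2^{-k-3}$.
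\end{lemma}

\begin{proof}
Let $\cP$ be the set of primes up to $L^L$ which do not divide $W$. By Definition \ref{regular} and Lemma \ref{tame}, the images of the measures $f1_{R_i}/|R_i|$ satisfy the hypotheses of Lemma \ref{local count}. Hence $\cL_L\geq2^{-k-2}$. By \eqref{contains}, every frequency of $F_R^{D+1}-F_R^D$ has denominator greater than $L^D$. Telescoping, and using \eqref{as local} with Lemmas \ref{weyl1}(2) and \ref{moments}, gives $|\cL_{D+1}-\cL_D|\leq C^DL^{-\gamma D}$. The sum of these errors over $D\geq L$ is $o(1)$.
\end{proof}

\subsection{Choosing a scale}
We next find a scale at which $Z$ itself contains many configurations, in a smoothed sense. The argument is an entropy version of Bourgain's pigeonholing over scales \cite{Bou}. Put
\[
V=W^{L^{19}},\qquad n_*=L^{17},\qquad Y_n=\lfloor N^{1/d}\exp(-L^{59})\rfloor M^{3(n_*-n)}\quad(0\leq n\leq n_*).
\]
Then $V\leq\exp(L^{35})$ and $Y_n\geq\exp(L^{98})$. For $1\leq i\leq k$, let $\mu_{i,n}$ be the uniform probability measure on $c_iV^{nd_i}\cdot[MY_n^{d_i}]$, and set
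\[
\kappa_{i,n}=\mu_{i,n}*\mu_{i,n+1}*\dots*\mu_{i,n_*},\qquad g_{i,n}(x)=\E_{h\sim\kappa_{i,n}}1_Z(x+h).
\]
For fixed $i$, call the elements of $c_iV^{nd_i}\cdot[Y_n^{d_i}]$ the \emph{$n$-shifts}. Translation by an $n$-shift changes $\mu_{i,n}$ and $\kappa_{i,n}$ by at most $2/M$ in $\ell^1$. The supports of $\mu_{i,n+1}$ and $\kappa_{i,n+1}$ consist of $n$-shifts. Each $g_{i,n}$ takes values in $[0,1]$, has sum $|Z|$, and is supported on at most $3N$ integers.

\begin{lemma}[A good scale]\label{scale}
There is $n\leq n_*-2$ such that, for every $y\in[Y_n]$,
\[
\sum_{x\in Z}\prod_{i=1}^kg_{i,n+1}\bigl(x+P_i(V^ny)\bigr)\geq\exp(-L^{17})N.
\]
\end{lemma}

\begin{proof}
The entropy $H_{i,n}$ of the distribution $g_{i,n}/|Z|$ lies between $\log|Z|$ and $\log3N$. Since $g_{i,n}=\E_{h\sim\mu_{i,n}}g_{i,n+1}(\cdot+h)$, Pinsker's inequality gives
\[
H_{i,n}-H_{i,n+1}\geq\frac1{2|Z|^2}\,\E_{h\sim\mu_{i,n}}\norm{g_{i,n+1}(\cdot+h)-g_{i,n}}_1^2.
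\]
By the pigeonhole principle, there is $n$ with $\sum_i(H_{i,n}-H_{i,n+2})\ll1/L$. Fix $i$ and drop it from the notation. Then
\[
\E_{h\sim\mu_m}\norm{g_{m+1}(\cdot+h)-g_m}_1=o(|Z|)\qquad(m=n,n+1).
\]
The case $m=n$ and the approximate invariance of $\mu_n$ show that $\norm{g_{n+1}(\cdot+u)-g_{n+1}}_1=o(|Z|)$ for every $n$-shift $u$. As $\mu_{n+1}$ is supported on $n$-shifts, the case $m=n+1$ then gives $\norm{g_{n+2}-g_{n+1}}_1=o(|Z|)$.

Let $\tau=|Z|/(24kN)$. Translation by an element of the support of $\kappa_{n+2}$ changes $g_{n+1}$ by at most $2/M\leq\tau$ pointwise. So for each $n$-shift $u$,
\[
\#\{x\in Z:g_{n+1}(x+u)\leq\tau\}\leq\sum_{x:\,g_{n+1}(x+u)\leq2\tau}g_{n+2}(x)\leq6\tau N+o(|Z|).
\]
Take $u=P_i(V^ny)$ and sum over $i$. For at least half of the $x\in Z$, all $k$ factors exceed $\tau$. Finally $\tau^k|Z|/2\geq\exp(-L^{17})N$.
\end{proof}

\subsection{Returning to the integers}

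\begin{proof}[Proof of Lemma \ref{counting}]
Take $n$ from Lemma \ref{scale} and put
\[
D=L^{18},\quad Q=L^D,\quad Y=Y_n,\quad v_i=c_iV^{nd_i},\quad s_i=v_iV^{d_i},\quad N_i=MY_{n+1}^{d_i}.
\]
The measure $\kappa_i=\kappa_{i,n+1}$ is an average of translates of the uniform measure on $s_i\cdot[N_i]$, and is supported on $s_i\cdot[2N_i]$. Note that $s_i$ divides $W^{L^{37}}$, the common difference of the cells, and that $N_i\geq\exp(L^{98})$. Define
\[
\Lambda(f_0,\dots,f_k)=\sum_x\E_{y\in[Y]}f_0(x)\prod_{i=1}^kf_i(x+v_iy^{d_i}).
\]
We shall replace the $i$-th copy of $f$ by
\[
G_i(z)=\sum_{\theta\in\Theta_D}a_i(z,\theta)e(\theta z),\qquad a_i(z,\theta)=\E_{h\sim\kappa_i}f(z+h)e(-\theta(z+h)).
\]
Write $R(z)$ for the cell containing $z$. A translate of $s_i\cdot[N_i]$ is a union of cells together with at most $2\ell$ further points. Hence
\begin{equation}\label{mixture}
a_i(z,\theta)=\E_{h\sim\kappa_i}\E_{x\in R(z+h)}f(x)e(-\theta x)+O(e^L\ell/N_i).
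\end{equation}
In what follows we often use the bound $(4e^L|\Theta_D|)^{2k}\leq M$.

\emph{The size of $G_i$.} By \eqref{mixture}, we have $G_i(z)=\E_hF_{R(z+h)}^D(z)+O(1)$, and $G_i$ is supported on $O(N)$ points. Thus
\[
\norm{G_i}_{2k}^{2k}\ll N+\sum_{x\in Z}\E_{h\sim\kappa_i}\bigl|F_{R(x)}^D(x-h)\bigr|^{2k}.
\]
The frequencies of $|F_R^D|^{2k}$ have denominators which are at most $M$ and coprime to $s_i$. So the average over $h$ is $\|F_{R(x)}^D\|_{2k}^{2k}+O(M^2/N_i)$. Lemma \ref{moments} gives
\begin{equation}\label{G size}
\norm{G_i}_{2k}\leq C^DN^{1/2k}.
\end{equation}

\emph{Replacing $f$ by $G_i$.} We have $\hat G_i=m_i\hat f$, where
\[
m_i(\xi)=\sum_{\theta\in\Theta_D}\E_{h\sim\kappa_i}e((\xi-\theta)h).
\]
Multiplication by $s_i$ permutes the $M^{-1}$-separated set $\Theta_D$. Therefore, apart from a $\theta$ for which $s_i\theta$ is nearest to $s_i\xi$, the terms contribute $O(M^2/N_i)$ in total. In particular $m_i\ll1$.

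Suppose that $v_i\xi\equiv a/q+\beta\pmod1$ with $q\leq Q$ and $|\beta|\leq QY^{-d_i}$. Every prime power dividing $q$ has exponent at most $L^{19}$, so the denominator of $V^{d_i}a/q$ is coprime to $W$. By \eqref{contains}, this fraction equals $s_i\theta$ for some $\theta\in\Theta_D$. For $h$ in the support of $\kappa_i$, the distance from $(\xi-\theta)h$ to $\Z$ is at most
\[
2N_iV^{d_i}|\beta|\leq2M^{1-3d_i}V^{d_i}Q\leq1/M.
\]
Hence $m_i(\xi)=1+O(1/M)$ whenever $v_i\xi\in\mathfrak M_i(Q,Y)$.

It follows that $f-G_i$ is a sum of two functions. One has $\ell^2$ norm $O(\norm f_2/M)$. The other has $\ell^2$ norm $O(\norm f_2)$ and satisfies the vanishing hypothesis of Lemma \ref{weyl1}(1). Apply H\"older's inequality to the first and that lemma to the second. Telescoping and using \eqref{G size}, we obtain
\begin{equation}\label{replace}
|\Lambda(f,\dots,f)-\Lambda(f,G_1,\dots,G_k)|\leq(Q^{-\gamma}+M^{-1})C^DN\leq e^{-D}N.
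\end{equation}

\emph{The main term.} Expand each $G_i$ in $\Lambda(f,G_1,\dots,G_k)$. Replace $x$ by a uniformly random $x'\in R(x)$, which does not change the sum. Replace $y$ by $y+V^dy'$ with $y'$ uniform in $[\ell]$, which changes it by $O(NMV^d\ell/Y)$.

These substitutions move the first argument of $a_i$ by $s_iu$, for an integer $u\ll V^d\ell Y^{d_i-1}$. This changes $a_i$ by $O(e^L|u|/N_i)=O(M^{-3})$, so we may keep $a_i$ at its original argument. For fixed $\theta_1,\dots,\theta_k$, the only dependence on $y'$ is then through
\[
e\Bigl(\sum_{i=1}^k\theta_iP_i\bigl(V^n(y+V^dy')\bigr)\Bigr).
\]
The $\theta_i$ have a common denominator which is at most $M$ and coprime to $V$. The average over $y'$ therefore equals the complete average $\E_ye(\sum_i\theta_iP_i(y))$, up to an error $O(M/\ell)$. Inserting \eqref{mixture} and summing over the $\theta_i$, we arrive at
\[
\Lambda(f,G_1,\dots,G_k)=\sum_x\E_{y\in[Y]}\E_{h_1,\dots,h_k}\cL_D\bigl(R(x),R(z_1),\dots,R(z_k)\bigr)+O(N/M),
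\]
where $z_i=x+v_iy^{d_i}+h_i$ and the $h_i\sim\kappa_i$ are independent.

The summand vanishes if one of the cells is not contained in $Z$. Otherwise it is at least $2^{-k-3}$, by Lemma \ref{cells}. So Lemma \ref{scale} bounds the main term below by $2^{-k-3}\exp(-L^{17})N$. With \eqref{replace}, this gives $\Lambda(f,\dots,f)\gg\exp(-L^{17})N$. The number of pairs $(x,V^ny)$ for which $A$ contains \eqref{config} is therefore at least
\[
\alpha^{k+1}Y\Lambda(f,\dots,f)\geq\exp(-L^{60})N^{1+1/d}.\qedhere
\]
\end{proof}

\section{Lower-order terms}\label{lower sec}

In \S\ref{counting sec} we used the homogeneity of the $P_i$ to apply Weyl's inequality uniformly along the multiples of $V^n$. With linear terms present, a progression whose parameter is highly divisible looks $p$-adically like an arithmetic progression. This is a genuine obstruction.

\begin{proof}[Proof of Theorem \ref{lower}]
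By Rankin's theorem \cite{Ran}, for each $m\in\N$ there is a set $B_m$ of integers in $[0,4^m/2)$ which has no non-trivial arithmetic progression of length $k+1=2^s+1$, and which satisfies
\[
|B_m|\geq4^m\exp\bigl(-O_s(m^{1/(s+1)})\bigr).
\]
Let $m$ range over the powers of two $1,2,4,\dots$ up to $\log_2N$. Choose $a$ modulo $2$ and $a_m$ modulo $4^m$ independently and uniformly. Let $A$ consist of those $x\in[N]$ such that $x\equiv a\pmod2$ and, for every $m$, the least non-negative residue of $x+a_m$ modulo $4^m$ lies in $B_m$. The expected density of $A$ is $\frac12\prod_m|B_m|4^{-m}$, which is of the required size.

Suppose that $A$ contains the configuration with parameter $y\neq0$. Since $2y+y^3$ is even and has modulus less than $N$, the integer $y$ is even and $|y|<N$. Choose $m$ in our range such that $2^m$ divides $y$ but $4^m$ does not. Then $iy+y^{i+1}\equiv iy\pmod{4^m}$ for $1\leq i\leq k$. The corresponding residues $b_0,\dots,b_k\in B_m$ have $b_0\neq b_1$. Their second differences are multiples of $4^m$ of modulus less than $4^m$, and so vanish. This contradicts the choice of $B_m$.
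\end{proof}

\end{document}
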